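# Directional transience implies the polynomial ballisticity condition in every elliptic i.i.d. environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider nearest-neighbour random walk in an i.i.d. environment on $\mathbb Z^d$, $d\ge2$, and assume only that the transition probabilities are positive. We prove that if the walk is transient in some direction with positive probability, then the probability that it ever backtracks by $L$ decays faster than every power of $L$. Hence the polynomial condition $(P)_M$, the standing hypothesis of the ballistic theory, holds automatically. Under uniform ellipticity this gives Sznitman's condition $(T)$ and the central limit theorem. Without uniform ellipticity it removes the hypothesis $(P)_M$ from the known ballisticity criteria, and it determines the ballistic phase of the planar Dirichlet model.

## 1. Introduction

An environment $\omega$ assigns to each $x\in\mathbb Z^d$ a probability vector $\omega(x,\cdot)$ on the $2d$ unit steps, called the *row* at $x$. Throughout, $d\ge2$, the rows are i.i.d. under $\mathbb P$, and they are *elliptic*: all entries are almost surely positive. They are *uniformly elliptic* if the entries are bounded below by a positive constant. We write $P_{x,\omega}$ for the quenched law, $P_x$ for the annealed law, and $A_\ell=\{X_n\cdot\ell\to\infty\}$.

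### Previous results

Zerner and Merkl [ZM] proved that $P_0(A_\ell)\in\{0,1\}$ when $d=2$. Berger [B] proved that a uniformly elliptic walk in $d\ge5$ has at most one nonzero limiting velocity. Two preprints of September 2026 go much further. The first [O1] proves the zero–one law for elliptic environments in $d\ge3$. The second [O2] proves that, under uniform ellipticity, $P_0(A_\ell)=1$ implies a nonzero velocity.

The finer theory rests on quantitative forms of transience.

- Sznitman's condition $(T)|\ell$ [S] asks that, for $\ell'$ near $\ell$, the probability of leaving the slab $\{|x\cdot\ell'|<L\}$ at the back decays exponentially in $L$.
- The polynomial condition $(P)_M|\ell$ [BDR] asks that, for a sufficiently large $L$, the walk leaves a box of length of order $L$ in direction $\ell$, and width at most of order $L^3$, through its front with probability at least $1-L^{-M}$.

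Whether directional transience implies these conditions is a long-standing question; see the introduction of [FK]. Without uniform ellipticity, the general criteria for positive speed and for the central limit theorem [CR, BRS, FK] all assume $(P)_M$.

### New results

**Theorem 1.** *Let $d\ge2$ and let the environment be i.i.d. and elliptic. Suppose $P_0(A_\ell)>0$ for some $\ell\ne0$. Then there is a vector $v$ with $v\cdot\ell>0$ such that the walk almost surely tends to infinity with asymptotic direction $v$. Moreover, for every open cone $\mathcal C\ni v$ and every $M$,*
$$P_0\big(\operatorname{dist}(X_n,\mathcal C)>L\text{ for some }n\big)=O(L^{-M}).$$
*In particular $P_0(\inf_nX_n\cdot\ell\le-L)=O(L^{-M})$, and $(P)_M|\ell$ holds for every $M$.*

The versions of $(P)_M$ in the literature differ in the shape of the box. All of them follow from the cone estimate.

**Corollary 2.** *If the environment is uniformly elliptic and $P_0(A_\ell)>0$, then $(T)|\ell$ holds. The walk has nonzero velocity and satisfies the annealed and quenched functional central limit theorems.*

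*Proof.* Under uniform ellipticity, $(P)_M$ with $M>15d+5$ implies Sznitman's condition $(T')$ [BDR], which implies $(T)$ [GR]. Condition $(T)$ gives a nonzero velocity, all moments of the regeneration times, and the annealed theorem [S]. These moments give the quenched theorem [RS]. ∎

For positive weights $\alpha=(\alpha_e)$ indexed by the unit steps, put
$$\kappa(\alpha)=2\sum_e\alpha_e-\max_e(\alpha_e+\alpha_{-e}).$$
Condition $(E')_\beta$ of [BRS] says that, for some $\alpha$ with $\kappa(\alpha)>\beta$, we have $\mathbb E\prod_{e'\ne e}\omega(0,e')^{-\alpha_{e'}}<\infty$ for every $e$.

**Corollary 3.** *Suppose $P_0(A_\ell)>0$. Under $(E')_1$ the walk has nonzero velocity. Under $(E')_2$ it satisfies the annealed functional central limit theorem.*

*Proof.* These conclusions are proved in [BRS] under the additional hypothesis $(P)_M$ with $M\ge15d+5$. ∎

**Corollary 4.** *Let the rows be Dirichlet with parameters $\alpha$, where $\alpha_e\ne\alpha_{-e}$ for some $e$. In every dimension $d\ge2$, the velocity is nonzero if and only if $\kappa(\alpha)>1$. The annealed functional central limit theorem holds if $\kappa(\alpha)>2$.*

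*Proof.* The walk is directionally transient with positive probability [ST1], and $(E')_\beta$ holds when $\kappa(\alpha)>\beta$. The velocity is zero when $\kappa(\alpha)\le1$ [T]. ∎

This velocity criterion was known for $d\ge3$ [Sa]. The planar case is listed as open in [ST2].

**Relation to [O1, O2].** Theorem 1 and Corollary 2 contain the main theorems of both preprints, and our proof uses neither. The key estimate of [O2] says that, outside an event of superpolynomially small probability, the quenched probability of climbing $N$ levels without backtracking is at least $N^{-\beta}$, for some $\beta<1$. For almost surely transient walks, Corollary 2 could also be derived from that estimate. But the estimate is false without uniform ellipticity: in a Dirichlet environment, a single row violates it with polynomial probability. The main advance here is a quantitative theorem with no assumption on small transition probabilities. We do not prove exponential decay in that generality.

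### Method

We follow the quenched law of the walk from level to level and keep it spread out sideways.

1. A spread-out law is exponentially hard to destroy (Section 3 and Lemma 5.1). This replaces uniform ellipticity.
2. The quenched law spreads by itself at every large scale, with probability tending to one (Section 4).
3. Together these show that total loss of the spread at distance $n$ has probability smaller than a prescribed power of $n$ (Section 5).
4. The starting points that suffer such a loss do not percolate. A backtracking walk therefore meets many points from which it can escape (Section 6).

As in [B], we repeatedly use that disjoint paths cannot tell whether they share an environment. Lemma 3.1 adapts an idea of [ZM], and Lemma 3.2 is in the spirit of Janson's inequality [J]. The comparison of two walks follows [BS, BZ, RS]. From [O2] we take the argument for Lemma 2.1 and the use of a truncated variance as lateral scale. That paper also restarts the quenched law at stopping levels, and proves a quenched approximation along Gaussian scales.

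**Conventions.** $|\cdot|$ is the supremum norm. Constants $c,C$ may depend on the law of the environment and change from line to line. A site is *fresh* if no step has yet been taken from it. Given the steps observed so far, the rows at fresh sites are i.i.d. with their original law.

## 2. Regeneration and the asymptotic direction

Normalize $|\ell|=1$. We recall the regeneration structure of [SZ], which needs only ellipticity [ZM]. The event $D_\ell=A_\ell\cap\{X_t\cdot\ell\ge0\text{ for all }t\}$ has probability $p_\ell>0$. A *cut* is a strict record of $X_t\cdot\ell$ below which the walk never returns. On $A_\ell$ there is a first cut, after which the translated walk has law $P_0(\cdot\mid D_\ell)$. Under this law the *blocks* between successive cuts are i.i.d.

Let $L_i$ be the gain of $X\cdot\ell$ in block $i$. Let $R_i$ be its radius, the largest distance from its starting point. Each record is a cut with probability at least $p_\ell$, so by the renewal theorem a block contains a number of records with finite mean. Hence $m:=EL_1<\infty$.

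**Lemma 2.1.** $ER_1<\infty$.

*Proof.* Suppose not. Then $I(s)=E\min(R_1,s)$ is concave, unbounded and $o(s)$. For large $a$ define $N$ by $I(aN)=a/40$, so that $N\to\infty$ as $a\to\infty$. Constants below do not depend on $a$.

*A cone.* Truncate the radii at $5aN$ and apply the maximal ergodic inequality. The probability that $R_1+\dots+R_k>ak$ for some $k\le5N$ is at most $2I(5aN)/a\le1/4$. Choose $n_0$ so that, with probability at least $3/4$, we have $L_1+\dots+L_k\ge mk/2+1-n_0$ for all $k\ge0$.

Precede the blocks by $n_0$ steps $e$ with $e\cdot\ell=1$. In block $k+1$ we then have $|X|\le n_0+a(k+1)$ and $X\cdot\ell\ge1+mk/2$. So there are $b,c_0>0$ such that, with $P_0$-probability at least $c_0$, the walk stays in the cone $\{|x|\le ba\,x\cdot\ell\}$ until $X\cdot\ell>2mN$.

*An upper bound.* Let $\tau$ be the first time that $X_t\cdot\ell\notin[0,2mN]$, and put $M_t=1+\max_{t'\le t}X_{t'}\cdot\ell$. For a unit step $u$, put $Y(x)=u\cdot x/(ba)+x\cdot\ell$. On the cone, $0\le Y(x)\le2x\cdot\ell$.

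At the first time $t<\tau$ with $Y(X_t)>sM_t$, where $s\ge0$, the function $Y$ is at a strict record. The cone translated to the current position is therefore fresh. With conditional probability at least $c_0$ the walk stays in it until time $\tau$, and then $Y(X_t)\le(s+4)M_t$ for all $t<\tau$. Iterating and summing over $u$ gives
$$P_0\big(|X_t|>s\,ba\,M_t\text{ for some }t<\tau\big)\le Ce^{-cs}.\tag{2.1}$$

*A lower bound.* Fix $B\ge1$. Choose $i_0$ so that $L_1+\dots+L_i\le2mi$ for all $i\ge i_0$, except with probability $1/(200B)$. For large $a$,
$$\sum_{i_0\le i\le N}P(R_i>Bai)\ge\frac{I(BaN)-I(Bai_0)}{Ba}\ge\frac1{50B}.$$
So with probability at least $1/(200B)$, some $i\le N$ has both $R_i>Bai$ and $L_1+\dots+L_i\le2mi$. At some time in that block, $|X_t|>Bai/2$ and $M_t\le(1+2m)i$. Now (2.1) gives $p_\ell/(200B)\le Ce^{-cB}$, which is false for large $B$. ∎

By the strong law, on $A_\ell$ the walk has a deterministic asymptotic direction $v$ with $v\cdot\ell>0$. Relabel the axes and rescale so that $v_1=1$. Then $P_0(A_{e_1})>0$, and the preceding discussion applies to $e_1$, with the same $v$. From now on, cuts and blocks refer to $e_1$.

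The *level* of $x$ is $x_1$. Let $T_n$ be the first time that $(X_t-X_0)_1=n$. Define
$$B_n=\{T_n<T_{-1}\},\qquad D=\bigcap_{n\ge1}B_n,\qquad p=P_0(D),$$
$$P^+=P_0(\cdot\mid D),\qquad\delta_n=P_0(B_n\setminus D)\to0.$$
The walk almost surely leaves every slab, and $D=D_{e_1}$ up to a null set [ZM]. Under $P^+$, almost surely,
$$\max_{t\le T_n}|X_t-(X_t)_1v|=o(n).\tag{2.2}$$

Put $q(x)=P_{x,\omega}(D)$. By ellipticity, the event $\{q(0)>0\}$ is invariant under translation by $e_2$. Hence $q>0$ almost surely.

## 3. Two lemmas on intersections

**Lemma 3.1 (switching).** *Fix $\omega$. Run independent walks $X,X'$ from $x,x'$ until they leave a given slab. For sets $I,I'$ of exit points, let $f(z)$ and $f'(z)$ be the probabilities of exiting in $I$ and in $I'$ from $z$. The probability that $X$ exits in $I$, that $X'$ exits in $I'$, and that the two paths meet is at most $f'(x)+f(x')$.*

*Proof.* Let $S=\{f\le f'\}$. By the strong Markov property at the first visit to $S$,
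$$P_{x,\omega}(\text{visit }S,\text{ exit in }I)\le P_{x,\omega}(\text{visit }S,\text{ exit in }I')\le f'(x).$$
Likewise, $X'$ visits $S^c$ and exits in $I'$ with probability at most $f(x')$. A common site lies in $S$ or in $S^c$. ∎

A *sample* consists of a starting point, drawn from a fixed law, and a fixed number of walks from that point. The walks are independent given $\omega$, and each is stopped on leaving a finite box. Let $V$ be the set of sites from which the sample takes a step.

**Lemma 3.2 (sampling).** *Let $\mathcal A$ be a set of samples of annealed probability at least $1/2$, and let $g(\omega)$ be its quenched probability. Suppose that, for two samples in the same environment,*
$$P(\text{both lie in }\mathcal A,\ V\cap V'\ne\emptyset)\le\theta.$$
*Then $\mathbb P(g<1/8)\le Ce^{-c/\theta}$, with absolute constants.*

*Proof.* The hypothesis also holds for samples in independent environments. Indeed, the probability that both lie in $\mathcal A$ and $V\cap V'=\emptyset$ is the same in the two settings, and $(\mathbb Eg)^2\le\mathbb Eg^2$.

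Define the monotone, subadditive set function
$$\operatorname{cap}(S)=P(\mathcal A,\ V\cap S\ne\emptyset).$$
We have just shown that $E[\operatorname{cap}(V);\mathcal A]\le\theta$. Thus $\mathcal A^*=\mathcal A\cap\{\operatorname{cap}(V)\le8\theta\}$ has probability at least $3/8$.

Run $J=\lfloor1/(64\theta)\rfloor$ samples successively in one environment. Abort a sample just before any step that would make the capacity of its own set of departure sites exceed $8\theta$. Call it a success if it is completed and lies in $\mathcal A$.

Before each sample, the set $S$ of non-fresh sites has $\operatorname{cap}(S)\le1/8$. So the conditional probability of success is at least $P(\mathcal A^*,\,V\cap S=\emptyset)\ge1/4$. By Hoeffding's inequality, there are at most $3J/16$ successes with probability at most $e^{-J/128}$.

Given $\omega$, the expected number of successes is at most $gJ$. If $g<1/8$, Markov's inequality gives at most $3J/16$ successes with quenched probability at least $1/3$. Hence $\mathbb P(g<1/8)\le3e^{-J/128}$. ∎

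## 4. The quenched law spreads at every scale

Let $\xi_n=(X_{T_n}-X_0)_2$, and let $b_n$ be a median of $\xi_n$ under $P^+$. The goal of this section is Proposition 4.7.

### Joint cuts and the lateral scale

Take two walks $X,X'$ from sites $x,x'$ of level $0$, and put $Z_n=x_2-x_2'+\xi_n-\xi_n'$. Let $\hat P=\hat P_{x,x'}$ be their annealed law in a common environment, conditioned on $D\cap D'$. Let $\tilde P$ be the corresponding law in independent environments.

Since $q>0$ almost surely, $\mathbb E[q(x)q(x')]\ge c$ uniformly. It follows that under $\hat P$ each translated walk has law at most $CP^+$. By mixing, $\mathbb E[q(x)q(x')]\to p^2$ as $|x-x'|\to\infty$.

A level is a *joint cut* if neither walk goes below it after first reaching it. The paths before and after a joint cut use disjoint sets of rows. So at successive joint cuts the pair restarts: given the paths so far, its future has law $\hat P$ from the current positions. The same holds for $\tilde P$.

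A *stopping level* is a stopping time for the filtration generated by the two paths up to their arrivals at level $n$. We write $O_P(1)$ for variables that are tight, uniformly in the starting points and in the levels involved.

**Lemma 4.1.** *The following hold under $\hat P$ and under $\tilde P$.*

1. *Let $N$ be a stopping level and $\Lambda$ the first joint cut at or above $N$. Then $\Lambda-N=O_P(1)$ on $\{N<\infty\}$. An event determined at $N$ has probability at most $C$ times that of its intersection with $\{\Lambda=N\}$.*
2. *If $N=n$ and $h$ are deterministic, then $\xi_{n+1}-\xi_n$, $\xi_\Lambda-\xi_n$ and $\xi_{\Lambda+h}-\xi_{n+h}$ are $O_P(1)$.*
3. *If $|f|\le1$ and $f$ is $1/r$-Lipschitz, the expectation of $f(\xi_h)$ is $E^+f(\xi_h)+o(1)$ as $r\to\infty$, uniformly in $f,h,x,x'$.*

*Proof.* (1) Remove the conditioning, which costs a constant factor. Whenever both walks arrive at a new level, they both satisfy $D$ from there with conditional probability at least $c$. This proves the second assertion.

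Now test the levels $N+jK$ for $0\le j<J$. A test is passed if both walks climb $K$ further levels without going below the tested one. All tests fail with probability at most $(1-c)^J$. Some test is passed at a level that is not a joint cut with probability at most $2J\delta_K$. Choose $J$ and then $K$ large.

(2) The passage from $T_n$ to $T_{n+1}$ lies in one block. Under $P^+$, that block has radius greater than $t$ with probability at most $E[L_1;R_1>t]$. This gives the first claim, and the others follow from (1).

(3) Replace the conditioning on $D'$ by conditioning on $B_K'$, at a total variation cost $C\delta_K$. Let $\Lambda$ be the first cut of $X$ at or above level $K$. Then $\xi_{\Lambda+h}-\xi_\Lambda$ has exactly the $P^+$-law of $\xi_h$. For fixed $K$ it differs from $\xi_h$ by $O_P(1)$. Let $r\to\infty$ and then $K\to\infty$. ∎

Under $\tilde P$, the increments $\zeta_1,\zeta_2,\dots$ of $Z$ between joint cuts are i.i.d. and symmetric, and $\tilde P(|\zeta_1|=1)>0$. For $r\ge1$ define
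$$H(r)=1\big/\tilde E\min(1,\zeta_1^2/r^2).$$
This function is continuous and strictly increasing to infinity. It satisfies $H(\lambda r)\le\lambda^2H(r)$ for $\lambda\ge1$, so $H(r)\le Cr^2$. Let $\sigma=H^{-1}$. The next lemma says that $\sigma(n)$ is the lateral scale at height $n$.

**Lemma 4.2.** *For all $h$ and $r\ge1$,*
$$E^+\min\Big(1,\ r^{-2}\max_{n\le h}|\xi_n-b_n|^2\Big)\le Ch/H(r).\tag{4.1}$$
*For fixed $A\ge1$, as $n\to\infty$,*
$$\sup_a\tilde P\big(|\xi_n-\xi_n'-a|\le\sigma(n/A)\big)\le CA^{-1/2}+o(1).\tag{4.2}$$

*Proof.* Symmetrization, Lemma 4.1(1) at the first exceedance, and Lévy's inequality give
$$P^+\big(\max_{n\le h}|\xi_n-b_n|\ge t\big)\le2\tilde P\big(\max_{n\le h}|\xi_n-\xi_n'|\ge t\big)\le C\tilde P(|\zeta_1+\dots+\zeta_h|\ge t).$$
Truncation at $r$ gives $\tilde E\min(1,(\zeta_1+\dots+\zeta_h)^2/r^2)\le h/H(r)$. Integrating in $t$ proves (4.1).

Next, $\xi_n-\xi_n'=\zeta_1+\dots+\zeta_\nu+O_P(1)$, where $\nu$ indexes the first joint cut at or above $n$. Each level is a joint cut with probability at least $p^2$, so $\nu\ge cn$ with probability $1-o(1)$. Given the joint cut levels and the $|\zeta_i|$, the signs are independent and fair, because the two walks can be exchanged between consecutive joint cuts.

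The Kolmogorov–Rogozin–Esseen inequality [P, Ch. III] therefore bounds the conditional probability of any interval of length $4r$ by
$$C\Big(\sum_{i\le\nu}\min(1,\zeta_i^2/r^2)\Big)^{-1/2}.$$
For $r=\sigma(n/A)$, the sum over $i\le cn$ has mean of order $A$ and variance at most its mean. Chebyshev's inequality gives (4.2). ∎

### Comparison with independent walks

We have no second moment, so large jumps may contribute to the lateral motion. We first show that two distant walks do not jump together.

**Lemma 4.3.** *Fix $0<\varepsilon<1/10$ and $0<\eta\le c\varepsilon^2$, with $c$ small. If $|x_2-x_2'|\ge r$ and $h\le\eta H(r)$, then, uniformly as $r\to\infty$,*
$$\hat P\big(|\xi_h-b_h|>11\varepsilon r,\ |\xi_h'-b_h|>11\varepsilon r\big)\le C\eta^2\varepsilon^{-4}+o(1).$$

*Proof.* Put $s=\varepsilon r$. Say that a walk *deviates* if $|\xi_n-b_n|\ge s$ for some $n\le h$. By (4.1), this has probability at most $C\eta\varepsilon^{-2}$.

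Each level $i$ is a cut with $P^+$-probability at least $p$. So with positive probability $i$ is a cut, and neither the whole walk nor the walk after $T_i$ deviates. Hence
$$|b_{i+j}-b_i-b_j|\le3s\qquad(i+j\le h).\tag{4.3}$$

Let $N$ be the first level at which either walk deviates, and let $\Lambda$ be the first joint cut at or above $N$. The probability that $N\le h$ and one of the walks restarted at $\Lambda$ also deviates is at most $C\eta^2\varepsilon^{-4}$. Discard this event. Discard also $\{N\le h,\ \Lambda>N+K\}$, whose probability is uniformly small when $K$ is large.

*Trials.* Divide each walk into trials. A trial that begins at the first-arrival point $z$ of a level has the tube
$$\{y:\ y_1\ge z_1,\ |(y-z)_2-v_2(y-z)_1|\le s\}.$$
Each walk has its own independent clock, which rings at each level with probability $1/(Lr)$, where $L$ is a large constant. A new trial begins at level $n$ if the clock rings there, or if the walk has left its current tube by time $T_n$.

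Suppose one walk, say $X$, begins no trial at the levels of $[N,N+K]$. Its arrival points at levels $N-1,\dots,N+K$ then lie in one tube. By (4.3), for large $r$ we have $|\xi_n-b_n|\le7s$ at those of these levels that are at most $h$. Using (4.3) again at $\Lambda$ gives $|\xi_h-b_h|\le11s$. So it remains to bound the probability that $N\le h$ and both walks begin a trial in $[N,N+K]$.

*Independence of the trials.* Remove the conditioning on $D\cap D'$. The *state* of a trial at level $n$ consists of the current position and the rows of its tube below level $n$, all relative to the trial's starting point. To obtain the next state, reveal the rows of the tube at level $n$, run the walk until it reaches level $n+1$ or leaves the tube, and consult the clock.

Given all rows below level $n$ and both paths so far, this transition depends only on the current state. Thus the states follow a fixed Markov kernel. The two transitions are conditionally independent whenever the tubes are disjoint. Requiring the walks to survive only decreases probabilities.

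The tubes are disjoint at all levels below $N$, since $|Z|\ge r-2s>4s$ there. Being parallel, they remain disjoint until one of the walks begins a new trial. Let $u_n$ be the probability that the single Markov chain begins a trial at level $n$. Decompose according to the first new trial at or above $N$. The probability that $n_0\le N\le h$ and both walks begin a trial in $[N,N+K]$ is then at most
$$C\sum_{n=n_0}^{h+K}u_n(u_n+\dots+u_{n+K})\le C(K+1)\sum_{n=n_0}^{h+2K}u_n^2.\tag{4.4}$$

*Estimating $u_n$.* Let $f_n$ be the probability that a trial ends after $n$ levels without its clock ringing. By (2.2), a walk satisfying $D$ stays in its tube until the clock rings, except with probability $o(1)$. So for large $r$,
$$\sum_nf_n\le1-p/2,\qquad\sum_{n>j}f_n\le\delta_j+o(1).$$
Therefore $u^0=\sum_{i\ge0}f^{*i}$ has total mass at most $2/p$ and is tight as $r\to\infty$. Decomposing at the last ring gives $u_n\le u_n^0+2/(pLr)$. Since $h\le Cr^2$, the bound (4.4) is at most
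$$C(K+1)\Big(\sum_{n\ge n_0}u_n^0+L^{-2}\Big)+o(1).$$
Also $\hat P(N<n_0)\to0$. Let $r\to\infty$, then $n_0\to\infty$, then $L\to\infty$, and finally $K\to\infty$. ∎

For a $1/r$-Lipschitz function $f:\mathbb R\to[-1,1]$, put
$$\Delta_h(f)=\big|\hat E_{x,x'}f(\xi_h-\xi_h')-\tilde Ef(\xi_h-\xi_h')\big|.$$

**Lemma 4.4.** *The following hold uniformly as $h,r\to\infty$.*

1. *For every $\varepsilon>0$ and every sufficiently small fixed $\eta$: if $|x_2-x_2'|\ge r$ and $h\le\eta H(r)$, then $\Delta_h(f)\le\varepsilon\eta+o(1)$.*
2. *If $|f''|\le r^{-2}$, then $\Delta_h(f)\le Ch/H(r)+o(1)$ for all $x,x'$.*

*Proof.* Put $u=\xi_h-b_h$ and $u'=\xi_h'-b_h$. By Lemma 4.1(3), it suffices to compare the expectations of
$$g=f(u-u')-f(u)-f(-u')+f(0).$$
In case (2), $|g|\le4\min(1,|u|/r)\min(1,|u'|/r)$. Apply Cauchy–Schwarz and (4.1).

In case (1), $|g|\le4\min(1,|u|/r,|u'|/r)$. Consider the unconditioned laws in a common environment and in independent environments, both restricted to $B_h\cap B_h'$. Each has mass $p^2+o(1)$, and after normalization they are within $o(1)$ of $\hat P$ and $\tilde P$. They agree on pairs of paths that do not meet below level $h$.

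Apply Lemma 3.1 to the disjoint target sets $\{|u|<r/2\}$ and $\{|u'|<r/2\}$ at level $h$. In a common environment, the paths meet with probability at most
$$4P_0(B_h,\ |u|\ge r/2)\le C\eta+o(1).$$
The same bound holds in independent environments, because the total masses agree up to $o(1)$.

Now use Lemma 4.3 with a parameter $\varepsilon'$. Its analogue under $\tilde P$ is immediate from (4.1). We obtain
$$\Delta_h(f)\le C\varepsilon'\eta+C\eta^2(\varepsilon')^{-4}+o(1).$$
Choose $\varepsilon'$ and then $\eta$ small. ∎

**Telescoping.** Fix $J$. Let $S$ be the symmetric random walk whose steps have the $\tilde P$-law of $\xi_h-\xi_h'$. Let $\Phi:\mathbb R^{J+1}\to[-1,1]$ be $1/r$-Lipschitz in the supremum norm, and define
$$\Phi_j(z_0,\dots,z_j)=E\,\Phi(z_0,\dots,z_j,z_j+S_1,\dots,z_j+S_{J-j}).$$
Evaluating along $Z_0,Z_h,Z_{2h},\dots$ gives
$$\hat E\,\Phi(Z_0,\dots,Z_{Jh})-\Phi_0(Z_0)=\sum_{j<J}\hat E[\Phi_{j+1}-\Phi_j].\tag{4.5}$$

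Restart the pair at the first joint cut at or above $jh$. By Lemma 4.1(2), the $j$th term is bounded, up to $o(1)$, by the mean of $\Delta_h(f_j)$, where
$$f_j(u)=\Phi_{j+1}(Z_0,\dots,Z_{jh},Z_{jh}+u)$$
and the starting separation is $Z_{jh}+O_P(1)$. Under $\tilde P$ the corresponding terms are all $o(1)$. So $S_J$ and $\xi_{Jh}-\xi_{Jh}'$ under $\tilde P$ have asymptotically the same expectations for such test functions.

### The walks are rarely close

**Lemma 4.5.** *There are $c,C$ such that, for every $M\ge1$, all large $m$, and $|Z_0|\ge\sigma(m)$, the following event has $\hat P$-probability at least $cM^{-1/2}$:*

- *$|Z|>\sigma(m)/4$ at every joint cut up to level $Mm$, and*
- *$|Z|\ge\sigma(Mm)$ at one of the first $CMm$ joint cuts.*

*Proof.* Put $s=\sigma(m)$ and assume $Z_0\ge s$. Let $r=s/5$, $h=\lfloor\eta H(r)\rfloor$ and $J=\lceil C_1Mm/h\rceil$. For a large constant $C_1$, (4.2) and symmetry give $P(S_J\ge3\sigma(Mm))\ge1/4$. We claim that
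$$P\big(\min_{j\le J}S_j\ge-s/4\big)\ge cM^{-1/2},\tag{4.6}$$
with $c$ independent of the small parameter $\eta$.

Perturb the steps by independent continuous symmetric noise of total size at most $s/16$, and call the result $S'$. By the Sparre Andersen theorem [F, Ch. XII],
$$w_n:=P(S_1',\dots,S_n'>0)=\binom{2n}n4^{-n}\asymp(n+1)^{-1/2}.$$
Let $J_0=\lfloor c'm/h\rfloor$ with $c'$ small. By (4.1) and Lévy's inequality, $\min_{j\le2J_0}S_j'\ge-3s/16$ with probability at least $7/8$. By time reversal, this minimum is attained in $[0,J_0]$ with probability at least $1/2$.

Let $a_j=P(S_j'=\min_{i\le j}S_i'\ge-3s/16)$. Then $\sum_{j\le J_0}a_jw_{2J_0-j}\ge3/8$. Hence
$$P\big(\min_{j\le J}S_j'\ge-3s/16\big)\ge\sum_{j\le J_0}a_jw_{J-j}\ge\frac{3w_J}{8w_{J_0}}\ge cM^{-1/2},$$
which proves (4.6). By Harris's inequality, this event and $\{S_J\ge3\sigma(Mm)\}$ occur together with probability at least $cM^{-1/2}$.

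Apply (4.5) to $\Phi=\phi_1(\min_jz_j)\phi_2(z_J)$. Here $\phi_1$ rises linearly from $0$ to $1$ on $[s/2,3s/4]$, and $\phi_2$ does so on $[2\sigma(Mm),3\sigma(Mm)]$. The $j$th difference vanishes when $Z_{jh}\le s/2$. Otherwise Lemma 4.4(1) applies. Therefore
$$\hat P\big(Z_{jh}>s/2\text{ for all }j\le J,\ Z_{Jh}\ge2\sigma(Mm)\big)\ge cM^{-1/2}-CM\varepsilon-o(1).$$

On this event, a joint cut with $|Z|\le s/4$ between two consecutive grid levels requires a movement of $s/4$ both before and after it. Restart at the first such cut and use (4.1). The probability is at most $C\eta^2+o(1)$ per interval, and $CM\eta+o(1)$ in total.

Finally, the first joint cut at or above $Jh$ has index at most $Jh$, and its separation is $Z_{Jh}+O_P(1)$. Choose $\varepsilon$ and $\eta$ small in terms of $M$. ∎

**Lemma 4.6.** *There is $C$ such that, for every $M\ge1$ and all large $m$,*
$$\sup_{x,x'}\sum_{n\le Mm}\hat P\big(|Z_n|\le\sigma(m)/4\big)\le C\sqrt M\,m.$$

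*Proof.* Let $\tau(m)$ be the supremum, over starting points, of the expected number of joint cuts before one with $|Z|\ge\sigma(m)$. It is finite. Indeed, with probability bounded below, one walk steps sideways, both step up, and the result is a joint cut at which $|Z|$ has increased by one.

Repeated attempts with Lemma 4.5 give
$$\tau(Mm)\le C\sqrt M\,\big(\tau(m)+Mm\big)$$
for large $m$. Iterate this with one fixed $M$ for which $C\sqrt M\le M/2$. By monotonicity, $\tau(m)\le Cm$ for all large $m$.

Now let $M$ be arbitrary. Along the joint cuts, alternately wait until $|Z|\ge\sigma(m)$ and until $|Z|\le\sigma(m)/4$. Each wait of the first kind contains at most $Cm$ joint cuts on average. Each wait of the second kind lasts more than $Mm$ levels with probability at least $cM^{-1/2}$. So the expected number of joint cuts up to level $Mm$ with $|Z|\le\sigma(m)/4$ is at most $C\sqrt M\,m$. Lemma 4.1(1) extends this to all levels. ∎

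**Proposition 4.7.** *There is $C_2$ such that, for every fixed $A\ge1$,*
$$\lim_{n\to\infty}\mathbb P\Big(\sup_aP_{0,\omega}\big(|\xi_n-a|\le\sigma(n/A)\mid D\big)>C_2A^{-1/4}\Big)=0.$$

*Proof.* Put $r_*=\sigma(n/A)$. Let $\psi_\omega$ and $\psi$ be the characteristic functions of $\xi_n$ under $P_{0,\omega}(\cdot\mid D)$ and $P^+$. We first show that, uniformly in $|\theta|\le1/r_*$,
$$\hat E_{0,0}\cos(\theta Z_n)=|\psi(\theta)|^2+o(1).\tag{4.7}$$

Fix $M\ge A$, then $\varepsilon>0$, then a large $J$. Put $m=n/M$ and $h=\lfloor n/J\rfloor$, so that $Z_n=Z_{Jh}+O_P(1)$. Apply (4.5) to $\Phi=\cos(\theta z_J)$.

When $|Z_{jh}|>\sigma(m)/8$, use Lemma 4.4(1) with $r=\sigma(m)/16$ and $\eta=256M/J$. These terms contribute at most $256M\varepsilon+o(1)$ in total.

Otherwise use Lemma 4.4(2) with $r=r_*$, at a cost of $CA/J+o(1)$ per term. By Lemma 4.1(1) and (4.1), for $0\le i<h$,
$$\hat P\big(|Z_{jh}|\le\sigma(m)/8\big)\le C\hat P\big(|Z_{jh+i}|\le\sigma(m)/4\big).$$
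So Lemma 4.6 bounds the expected number of such terms by $CJ/\sqrt M$.

The total error is at most $256M\varepsilon+CA/\sqrt M+o(1)$. This can be made arbitrarily small, which proves (4.7).

Under $\hat P_{0,0}$, the environment has density $q(0)^2/\mathbb Eq(0)^2$, and the walks are conditionally independent with law $P_{0,\omega}(\cdot\mid D)$. Thus (4.7) says that $\hat E|\psi_\omega|^2=|\psi|^2+o(1)$. Lemma 4.1(3) says that $\hat E\psi_\omega=\psi+o(1)$. Hence $\hat E|\psi_\omega-\psi|^2\to0$ uniformly. Since $q(0)>0$ almost surely,
$$r_*\int_{|\theta|\le1/r_*}|\psi_\omega-\psi|\,d\theta\to0\quad\text{in }\mathbb P\text{-probability}.$$

Esseen's inequality [P, Ch. III] bounds the supremum in the proposition by $Cr_*\int_{|\theta|\le1/r_*}|\psi_\omega|\,d\theta$. Finally, the Fejér kernel and (4.2) give
$$r_*\int_{|\theta|\le1/r_*}|\psi|^2\,d\theta\le C\tilde E\min\big(1,r_*^2/(\xi_n-\xi_n')^2\big)\le CA^{-1/2}+o(1).$$
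Cauchy–Schwarz completes the proof. ∎

## 5. Keeping the quenched law spread out

Fix $C_0>|v|$ and define the kernel
$$G_h(x,y)=P_{x,\omega}\big(B_h,\ X_{T_h}=y,\ \max_{t\le T_h}|X_t-x|\le C_0h\big).$$
It depends only on rows within distance $C_0h$ of $x$ and at levels in $[x_1,x_1+h)$. Concatenation gives $G_hG_{h'}\le G_{h+h'}$. By (2.2),
$$\mathbb E\sum_y\big|G_h(x,y)-P_{x,\omega}(D,\,X_{T_h}=y)\big|\to0.\tag{5.1}$$

A probability measure $\mu$ on one level is **$(m,k)$-spread** if $\mu\{x:x_2\in I\}\le1/k$ for every closed interval $I$ of length $\sigma(m)$. The property is preserved when $m$ or $k$ decreases.

The next two lemmas are stated for deterministic $\mu$. They apply equally when $\mu$ is determined by the rows below its level. In both, the output is a function of $\mu$ and the rows used by $\mu G_h$.

**Lemma 5.1 (refinement).** *There are constants $c_*\in(0,1)$ and $A$ with the following property. If $h$ is large and $\mu$ is $(Ah,k)$-spread, then, except with probability $Ce^{-ck}$, we have $\mu G_h\ge2c_*\mu'$ for some $(h/A,8k)$-spread $\mu'$.*

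*Proof.* Take $\mu$ on level $0$. Choose $c_1>0$ with $\mathbb P(q(0)\ge2c_1)\ge0.9$. Choose $n\ge192/c_1$ so large that, with probability at least $0.8$, at least $c_1n$ out of $n$ walks from one site in a common environment satisfy $D$. Put $r=\sigma(Ah)$.

A sample consists of $x\sim\mu$ and $n$ walks from $x$, stopped on leaving $\{y:0\le y_1<h,\ |y-x|\le C_0h\}$. Call a walk *successful* if it is counted by $G_h$ and $|\xi_h-b_h|\le r$. Let $\mathcal A$ be the set of samples with the following properties.

1. Every walk is successful, or exits at the bottom before reaching level $h_*$.
2. At levels below $h_*$, every walk stays within distance $r$ of $x$.
3. At least $c_1n$ walks are successful.
4. The second coordinates of the endpoints of successful walks are pairwise more than $\sigma(h/A)$ apart.

Choose the constant $h_*$ so that $n\delta_{h_*}$ is small. Choose $A$ so that $nA^{-1}$ and $n^2A^{-1/4}$ are small. On $D$, a walk spends a finite time below level $h_*$. So (2.2), (4.1) and Proposition 4.7 give $P(\mathcal A)\ge1/2$ for all large $h$.

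Consider two samples in $\mathcal A$, with starting points $x,x'$, whose departure sets meet. If an unsuccessful walk is involved, then $|x_2-x_2'|\le2r$. This has probability at most $4/k$.

For two successful walks, use Lemma 3.1. Any fixed endpoint $y$ satisfies $|y_2-x_2'-b_h|\le r$ with $\mu(dx')$-probability at most $2/k$, and likewise for $x$. So each of the $n^2$ pairs contributes at most $4/k$.

Lemma 3.2 therefore applies with $\theta=4(n^2+1)/k$. Except with probability $Ce^{-ck}$, the quenched probability of $\mathcal A$ is at least $1/8$. In that case let $\nu$ be the quenched expectation of
$$\mathbf 1_{\mathcal A}\,\frac1n\sum_{\text{successful walks}}\delta_{\text{endpoint}}.$$
Then $\nu\le\mu G_h$, and $\nu$ has mass at least $c_1/8$.

An interval of length $\sigma(h/A)$ receives at most one endpoint from a sample in $\mathcal A$. It can receive one only if $x_2$ lies in a certain interval of length $3r$. Its $\nu$-mass is therefore at most $3/(nk)$. After normalization this is at most $24/(c_1nk)\le1/(8k)$. Take $c_*=c_1/16$. ∎

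**Lemma 5.2 (growth).** *Let $K$ be large and $k=K^{1/5}$. Let $h,m$ be sufficiently large in terms of $K$, and let $\mu$ be $(m,k)$-spread. Then, except with probability $Ce^{-ck}$, we have $\mu G_h\ge c_*\mu'$ for some $(h/K,4k)$-spread $\mu'$. The constants $c,C$ do not depend on $K$.*

*Proof.* Put $h'=\lfloor m/A\rfloor$. By Lemma 5.1, $\mu G_{h'}$ has mass at least $2c_*$, except with probability $Ce^{-ck}$. By (5.1), the masses of $\mu G_h$ and $\mu G_{h'}$ differ by $o(1)$ in $L^1$, uniformly in $\mu$.

Let $Q(x)$ be the largest mass that $G_h(x,\cdot)$ gives to an interval of length $\sigma(h/K)$. Proposition 4.7 and (5.1) give $\mathbb E(Q(x)-C_2K^{-1/4})_+\to0$. So with probability $1-o(1)$,
$$\sum_x\mu(x)Q(x)\le2C_2K^{-1/4}\le c_*/(4k).$$
Let $\mu'$ be the normalization of $\mu G_h$. Take $h,m$ so large that the $o(1)$ terms are at most $e^{-k}$. ∎

### States and stages

We carry one measure for each scale. The finer measures have less weight but are harder to destroy. When a step fails, we fall back on them.

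Fix a large $\gamma$. Choose an integer $K\ge\max(2A,c_*^{-8})$, large in terms of $\gamma$, and put $k=K^{1/5}$. Choose $j_0$ so large that Lemmas 5.1 and 5.2 apply at all scales from $K^{2j_0}$ on. Finally, choose an integer $L_0\ge K^{2j_0+3}$ so that the uniform measure $\mu_0$ on $\{ie_2:0\le i<L_0\}$ is $(K^{2j_0},k)$-spread.

A **state of rank $j$ and weight $w$** at level $n_*$ is a family $(\mu^i)_{j_0\le i\le j}$ of probability measures on that level such that
$$\mu^i\text{ is }(K^{2i},2^{j-i}k)\text{-spread},\qquad\mu_0G_{n_*}\ge wc_*^{\,j-i}\mu^i.$$
The initial state is $\mu_0$, with rank $j_0$ and weight $1$.

A **stage** starts from such a state. For each $j_0\le i\le j+1$ and each multiple $n$ of $K^{2i-1}$ in $[K^{2i+1},K^{2j+3}]$, it has a *test* $(i,n)$. The test tries to produce a measure $\mu_n^i$ on level $n_*+n$ such that
$$\mu_n^i\text{ is }(K^{2i},2^{j+1-i}k)\text{-spread},\qquad\mu_0G_{n_*+n}\ge wc_*^{\,j+2-i}\mu_n^i.\tag{5.2}$$
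There are three cases.

- If $i\ge j-1$, apply Lemma 5.2 to $\mu^j$ with $h=n$.
- If $i\le j-2$ and $n<2K^{2i+3}$, apply Lemma 5.1 to $\mu^{i+2}$ with $h=n$.
- If $i\le j-2$ and $n\ge2K^{2i+3}$, apply Lemma 5.1 to $\mu^{i+1}_{n-h}$. Here $h\in[K^{2i+1},2K^{2i+1})$ is chosen so that $K^{2i+1}$ divides $n-h$.

Since $K\ge2A$, the input in each case satisfies the hypothesis of the lemma used, and the conclusion of the lemma gives (5.2). The test *fails* on the exceptional event of that lemma.

Perform the tests in increasing order of $n$, doing all tests with the same $n$ together. Stop at the first $n$ at which a test fails, or at $n=K^{2j+3}$.

- If no test fails, the final measures form a state of rank $j+1$ and weight $wc_*$. Put $Y=0$.
- Otherwise let $i$ be the smallest index that fails at the stopping level, and put $Y=j+2-i$. Every smaller index has a test at this level, and those tests succeeded. Their outputs form a state of rank $i-1$ and weight $wc_*^{\,j+3-i}$. If $i=j_0$, no measure remains; we call this **ruin** and stop.

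In both cases, the rank changes by $1-Y$ and the weight is multiplied by $c_*^{1+Y}$. The stage uses only rows below its final level, so the next stage begins with fresh rows.

For $y=j+2-i\ge1$, there are at most $K^{2y}$ tests of index $i$. The input of each is spread with second parameter at least $2^{y-4}k$. Conditionally on the earlier stages, therefore,
$$\mathbb P(Y=y)\le CK^{2y}\exp(-c\,2^yK^{1/5})\le K^{-\gamma y},\tag{5.3}$$
provided $K$ is large.

Let $\Sigma_t$ be the sum of $Y$ over the first $t$ stages. The rank is then $j_0+t-\Sigma_t$, and the weight is $c_*^{\,t+\Sigma_t}$. Ruin at stage $t$ requires $\Sigma_t=t+1$. At most $2^{s+t}$ sequences of $t$ nonnegative integers have sum $s$. So (5.3) gives, for large $K$,
$$\mathbb P(\text{ruin at stage }t)\le(4K^{-\gamma})^{t+1},\tag{5.4}$$
$$\mathbb P(\text{no ruin by stage }t,\ \Sigma_t\ge t/2)\le K^{-\gamma t/4}.\tag{5.5}$$

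The level $n_t$ reached after $t$ stages is always at most $L_0K^{2t}$. Suppose there is no ruin and $\Sigma_t<t/2$. Then the rank exceeds $j_0+t/2$, and it was first attained at the end of a complete stage. Hence
$$K^t\le n_t\le L_0K^{2t},\qquad\mu_0G_{n_t}(\mathbb Z^d)\ge c_*^{2t}\ge K^{-t/4}.\tag{5.6}$$

## 6. Proof of Theorem 1

### Bad cells do not percolate

Partition $\mathbb Z^d$ into cells $L_0z+[0,L_0)^d$, and run the translated construction of Section 5 from each cell. Choose $\kappa_0>0$ so that a cell contains a transition probability below $\kappa_0$ with probability at most $K^{-\gamma}$. Ellipticity makes this possible.

If cell $z$ contains such an entry, put $\rho_z=1$. Otherwise put $\rho_z=K^{3t}$ if its construction is ruined at stage $t$, and $\rho_z=0$ if it is never ruined. Call the cell *good* if $\rho_z=0$, and *bad* otherwise.

The first $t$ stages use only cells within distance $C_0K^{2t}+2\le K^{3t}$ of $z$. So the event $\{0<\rho_z\le s\}$ depends only on cells within distance $s$. Put $\beta=\gamma/4>d$. By (5.4),
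$$\mathbb P(\rho_z\ge s)\le\delta s^{-\beta}\quad(s\ge1),\qquad\text{where }\delta=9K^{-\gamma}.$$

We use the standard recursion for Boolean percolation [G]. Let $\pi(n)$ be the probability that a path of cells with $0<\rho\le n$ joins $\{|z|\le n\}$ to $\{|z|>2n\}$. This event depends only on cells with $|z|\le4n$.

A crossing at scale $20n$ meets the spheres of radii $20n$ and $40n$. Each sphere is covered by a bounded number of boxes of radius $n$ centred on it. Unless the crossing uses a cell with $\rho>n$, it yields a crossing at scale $n$ near each sphere, and these two events are independent. Therefore
$$\pi(20n)\le C\pi(n)^2+C\delta n^{d-\beta},\qquad\pi(1)\le C\delta,$$
with $C$ depending only on $d$. If $K$ was chosen large enough, induction gives
$$\pi(n)\le2C\,20^\beta\delta\,n^{d-\beta}\qquad(n=20^i).\tag{6.1}$$

### An exit estimate

From now on, constants may depend on all the choices above. Let
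$$U_N=\{x:\ |x_1|<N,\ |x|<N^3\},$$
and let $t$ be the least integer with $K^t\ge3N$. Use (6.1) with $n$ a small multiple of $\sqrt N$, the tail bound on $\rho$, and (5.5). Outside an event of probability $CN^{3d-(\beta-d)/2}$, the environment has two properties:

- Every path in $U_N$ whose endpoints are at least $\sqrt N$ apart meets a good cell.
- Every good cell that meets $U_N$ satisfies (5.6).

Fix such an environment. From a site $x\in U_N$ of a good cell, the walk can reach any given site of the cell's initial segment, within the cell, with probability at least $\kappa_0^{dL_0}$. By (5.6), it therefore has probability at least $cN^{-1/4}$ to *escape*. By this we mean that it reaches level $N$ without going below level $x_1-L_0$ and without moving farther than $C_3N^2$ from $x$, for a suitable constant $C_3$.

Consider the levels $-i\lceil2\sqrt N\rceil$. After reaching one of them, a walk that stays in $U_N$ must meet a good cell by the time it descends a further $\lceil\sqrt N\rceil$. An escape from the first such visit prevents it from reaching the next of these levels before leaving $U_N$. By the strong Markov property, the probability of exiting at the bottom is at most
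$$(1-cN^{-1/4})^{c\sqrt N}\le e^{-cN^{1/4}}.$$
The same argument with the thresholds $|x|=i\lceil2C_3N^2\rceil$ bounds the probability of a lateral exit.

Since $\gamma$ was arbitrary, we have proved that for every $M$,
$$P_0(\text{the walk exits }U_N\text{ elsewhere than at level }N)=O(N^{-M}).\tag{6.2}$$

### Conclusion

Let $E_n$ be the event that the walk exits $U_n$ at the top, and then exits $X_{T_n}+U_{\lceil n/2\rceil}$ at the top. Sum over the at most $Cn^{3d}$ possible values of $X_{T_n}$, bounding the quenched probability of arriving at each by one. Then (6.2) shows that $P_0(E_n^c)$ decays faster than every power of $n$.

On $\bigcap_{n\ge N}E_n$ the walk reaches all positive levels, and for $n\ge N$ it stays above level $n/2-1$ between $T_n$ and $T_{n+1}$. Hence $P_0(A_{e_1})=1$, so the walk almost surely has asymptotic direction $v$. Moreover, both $\delta_N$ and $P_0(\max_{t\le T_N}|X_t|>N^3)$ decay faster than every power of $N$.

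Test the levels $N,2N,\dots,N^2$ for a single walk, as in Lemma 4.1(1). The first cut at a positive level lies above $N^2$ with probability at most $(1-p)^N+N\delta_N$. Consequently the radius of the path up to that cut has all moments under $P_0$. The same holds under $P^+$, so the block radii have all moments.

The mean displacement $w$ of a block is a positive multiple of $v$. Choose $\varepsilon>0$ so that the closed ball of radius $\varepsilon$ about $w$ lies in $\mathcal C$. By moment bounds for i.i.d. sums, for every $M$,
$$P_0\big(\text{some point of block }i\text{ is farther than }\varepsilon i+L\text{ from }iw\big)\le C_M(i+L)^{-M-1}.$$
Summing over $i$, and including the path before the first cut, proves Theorem 1. ∎

## References

- **[B]** N. Berger, Limiting velocity of high-dimensional random walk in random environment, *Ann. Probab.* 36 (2008).
- **[BDR]** N. Berger, A. Drewitz, A. F. Ramírez, Effective polynomial ballisticity conditions for random walk in random environment, *Comm. Pure Appl. Math.* 67 (2014).
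- **[BZ]** N. Berger, O. Zeitouni, A quenched invariance principle for certain ballistic random walks in i.i.d. environments, in *In and Out of Equilibrium 2*, Birkhäuser, 2008.
- **[BS]** E. Bolthausen, A.-S. Sznitman, On the static and dynamic points of view for certain random walks in random environment, *Methods Appl. Anal.* 9 (2002).
- **[BRS]** É. Bouchet, A. F. Ramírez, C. Sabot, Sharp ellipticity conditions for ballistic behavior of random walks in random environment, *Bernoulli* 22 (2016).
- **[CR]** D. Campos, A. F. Ramírez, Ellipticity criteria for ballistic behavior of random walks in random environment, *Probab. Theory Related Fields* 160 (2014).
- **[F]** W. Feller, *An Introduction to Probability Theory and Its Applications*, vol. II, 2nd ed., Wiley, 1971.
- **[FK]** A. Fribergh, D. Kious, Local trapping for elliptic random walks in random environments in $\mathbb Z^d$, *Probab. Theory Related Fields* 165 (2016).
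- **[G]** J.-B. Gouéré, Subcritical regimes in the Poisson Boolean model of continuum percolation, *Ann. Probab.* 36 (2008).
- **[GR]** E. Guerra, A. F. Ramírez, A proof of Sznitman's conjecture about ballistic RWRE, *Comm. Pure Appl. Math.* 73 (2020).
- **[J]** S. Janson, Poisson approximation for large deviations, *Random Structures Algorithms* 1 (1990).
- **[O1]** OpenAI, A directional zero–one law under strict ellipticity, preprint, 23 September 2026, github.com/openai/math.
- **[O2]** OpenAI, Directional transience implies ballisticity, preprint, 23 September 2026, github.com/openai/math.
- **[P]** V. V. Petrov, *Sums of Independent Random Variables*, Springer, 1975.
- **[RS]** F. Rassoul-Agha, T. Seppäläinen, Almost sure functional central limit theorem for ballistic random walk in random environment, *Ann. Inst. H. Poincaré Probab. Statist.* 45 (2009).
- **[Sa]** C. Sabot, Random Dirichlet environment viewed from the particle in dimension $d\ge3$, *Ann. Probab.* 41 (2013).
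- **[ST1]** C. Sabot, L. Tournier, Reversed Dirichlet environment and directional transience of random walks in Dirichlet environment, *Ann. Inst. H. Poincaré Probab. Statist.* 47 (2011).
- **[ST2]** C. Sabot, L. Tournier, Random walks in Dirichlet environment: an overview, *Ann. Fac. Sci. Toulouse Math.* 26 (2017).
- **[S]** A.-S. Sznitman, On a class of transient random walks in random environment, *Ann. Probab.* 29 (2001); An effective criterion for ballistic behavior of random walks in random environment, *Probab. Theory Related Fields* 122 (2002).
- **[SZ]** A.-S. Sznitman, M. Zerner, A law of large numbers for random walks in random environment, *Ann. Probab.* 27 (1999).
- **[T]** L. Tournier, Integrability of exit times and ballisticity for random walks in Dirichlet environment, *Electron. J. Probab.* 14 (2009).
- **[ZM]** M. Zerner, F. Merkl, A zero-one law for planar random walks in random environment, *Ann. Probab.* 29 (2001).
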